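\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{parskip}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\pre}{pre}
\DeclareMathOperator{\suf}{suf}
\DeclareMathOperator{\wind}{wd}
\DeclareMathOperator{\Spec}{Spec}
\newcommand{\blambda}{\underline{\lambda}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\tl}{\tilde{\ell}}
\newcommand{\tom}{\tilde{\omega}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
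\newcommand{\cD}{\mathcal{D}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}

\begin{document}
\title{Random flat bundles and the Tracy--Widom law}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a cusped hyperbolic surface of area $A$, let $\chi:\pi_1(X)\to U(n)$ be a Haar random representation, and let $\lambda_0$ be the least eigenvalue of the Laplacian on the associated flat bundle. Zargar proved that $\lambda_0\geq\frac14-\varepsilon$ with high probability, and Hide showed that $\varepsilon$ may be taken of order $(\log\log n)^2/\log n$. We find the optimal rate and the limiting law: $(\pi An/4)^{2/3}(\frac14-\lambda_0)$ converges to the Tracy--Widom distribution of the Gaussian unitary ensemble. In particular, $\lambda_0>\frac14$ with probability tending to $0.969\ldots$. We also obtain a polynomial rate simultaneously for the bundles attached to all non-trivial irreducible representations of $U(n)$ whose signature has size at most $n^{1/100}$.
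\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{intro}
A regular graph is Ramanujan when its non-trivial spectrum lies inside that of its covering tree. Friedman~\cite{Fr} proved that a random regular graph on $N$ vertices misses this property by $o(1)$. Huang--McKenzie--Yau~\cite{HMY} showed that the discrepancy has order $N^{-2/3}$ and follows a Tracy--Widom law. For hyperbolic surfaces, the tree is replaced by the plane $\mathbb H$, whose spectrum is $[\frac14,\infty)$. The counterpart of Friedman's theorem is due to Hide--Magee~\cite{HM} for random covers of cusped surfaces, and to Zargar~\cite{Za} for random flat bundles over them. In this paper we prove the counterpart of the theorem of Huang--McKenzie--Yau for these bundles.

Throughout, $X=\Gamma\backslash\mathbb H$ is a \emph{cusped} hyperbolic surface: it is connected, orientable, complete and non-compact, of finite area $A$. The group $\Gamma$ is free, and we choose $\chi:\Gamma\to U(n)$ by sending a basis to independent Haar unitaries. A signature $\blambda$, that is, a non-increasing $n$-tuple of integers, determines an irreducible representation $\pi_{\blambda}$ of $U(n)$. We write $|\blambda|$ for the sum of the absolute values of its entries. Let $\Delta_\chi$ and $\Delta_{\chi,\blambda}$ be the Laplacians on the flat bundles with holonomy $\chi$ and $\pi_{\blambda}\circ\chi$. Zargar's theorem~\cite[Thm.~1.2]{Za} says that, for an absolute $c>0$ and each fixed $\varepsilon>0$,
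\begin{equation}\label{zargar}
\mathbb P\left[\inf\Spec(\Delta_{\chi,\blambda(n)})\geq\tfrac14-\varepsilon\right]\to1\qquad\text{if }0\neq|\blambda(n)|\leq c\,\frac{\log n}{\log\log n}.
\end{equation}
For the rank $n$ bundle itself, Hide~\cite{Hi} showed that one may take $\varepsilon=C(\log\log n)^2/\log n$.

Our main result gives the exact behaviour in this case. For $n\geq3$ the spectrum of $\Delta_\chi$ is almost surely discrete (Lemma~\ref{density}), and we list it as $\lambda_0\leq\lambda_1\leq\cdots$. Let $F_2$ be the Tracy--Widom distribution function of the Gaussian unitary ensemble (GUE)~\cite{TW}.

\begin{theorem}\label{ThmTW}
Let $X$ be a cusped hyperbolic surface of area $A$. For each fixed $k$, the vector
\[\left(\frac{\pi An}{4}\right)^{2/3}\left(\frac14-\lambda_0,\ \dots,\ \frac14-\lambda_{k-1}\right)\]
converges in distribution, as $n\to\infty$, to the $k$ largest points of the Airy point process of the GUE. In particular, for every $y\in\mathbb R$,
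\[\mathbb P\left[\inf\Spec(\Delta_\chi)\geq\frac14-y\left(\frac{4}{\pi An}\right)^{2/3}\right]\xrightarrow{n\to\infty}F_2(y).\]
\end{theorem}

Since $F_2$ is continuous and everywhere less than $1$, we obtain the following.

\begin{corollary}\label{Cor}
Let $\varepsilon_n>0$. Then $\mathbb P[\inf\Spec(\Delta_\chi)\geq\frac14-\varepsilon_n]\to1$ if and only if $n^{2/3}\varepsilon_n\to\infty$. Moreover, $\mathbb P[\inf\Spec(\Delta_\chi)>\frac14]\to F_2(0)=0.969\ldots$.
\end{corollary}

Our second theorem treats general signatures. It contains \eqref{zargar}, and adds a polynomial rate which is uniform over a polynomial range of signatures.

\begin{theorem}\label{ThmSig}
Let $X$ be a cusped hyperbolic surface. With probability tending to $1$ as $n\to\infty$,
\[\inf\Spec(\Delta_{\chi,\blambda})\geq\frac14-n^{-1/2000}\qquad\text{for all }\blambda\text{ with }0\neq|\blambda|\leq n^{1/100}.\]
\end{theorem}

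We have not optimized these exponents. By Corollary~\ref{Cor}, the first cannot be raised to $2/3$.

To prove Theorem~\ref{ThmTW}, we apply Selberg's trace formula with geodesics of length about $n^{1/3}$. The loop equations of Haar measure give a recursion for the moments of the geometric side. Its leading terms are indexed by common perpendiculars between closed geodesics, and counting these yields the recursion satisfied by the GUE at its edge.

The difficulty comes from the cusps. The loop equations only control words with fewer than $n$ letters, while a geodesic of length $n^{1/3}$ can have exponentially many. The long words cannot be discarded by the triangle inequality, and we remove them using a transfer operator.

\subsection{Relation to other works}
The proof of \eqref{zargar} rests on the strong convergence theorem of Bordenave--Collins~\cite{BC}. That theorem was extended to $|\blambda|\leq n^{1/42-\delta}$ by Magee--de la Salle~\cite{MS}, and to $|\blambda|\leq n^{1/3-\delta}$ by Chen--Garza-Vargas--van Handel~\cite{CGV}. For fixed $\varepsilon$, their results give \eqref{zargar} in these ranges. The new feature of Theorem~\ref{ThmSig} is therefore its rate. Its probabilistic input, Lemma~\ref{strong}, is an application of the polynomial method of \cite{CGTV,MS,CGV}.

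For random covers of closed surfaces, Hide--Macera--Thomas~\cite{HMT} proved a polynomial rate and suggested Tracy--Widom fluctuations at scale $n^{-2/3}$. He--Sun--Wu~\cite{HSW} study the expected number of eigenvalues in $(0,\frac14]$ in the Weil--Petersson model. I am not aware of an earlier polynomial rate or edge limit law for Haar random bundles over cusped surfaces.

Several ideas below have precedents. Edge universality by comparison of moments goes back to Soshnikov~\cite{So}, and we follow Feldheim--Sodin~\cite{FS} in using Chebyshev polynomials. Loop equations for Haar measure were iterated by Hastings~\cite{Ha} and Chatterjee~\cite{Ch}. Bourgade--Huang~\cite{BH} proved that loop equations characterize the Airy process; we do not use their theorem, but follow the same principle. The kernel of our recursion is the large-length form of Mirzakhani's~\cite{Mi}, and the geodesics that dominate are of the kind counted by Erlandsson--Souto~\cite{ES}. The transfer operator is of the type studied by Mayer~\cite{Ma} and M\"oller--Pohl~\cite{MP}.

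\subsection{Outline of the paper}
Section~\ref{prelim} contains preliminaries on words, counting, loop equations and the trace formula. In Section~\ref{random} we bound and compute moments of sums over geodesics with fewer than $n$ letters. In Section~\ref{cusp} we show that the other geodesics are negligible. Both theorems are proved in Section~\ref{minimal}. Section~\ref{comments} states what remains open.

\section{Preliminaries}\label{prelim}
We put
\[L:=(\pi An/4)^{1/3}\]
and assume that $n$ is large. Constants in $\lesssim$, $\asymp$ and $O(\cdot)$ may depend on $X$ and on fixed parameters. The symbol $\lessapprox$ also allows a fixed power of $\log n$. We write $o_P(1)$ for a quantity tending to $0$ in probability, and a.a.s.\ for ``with probability tending to $1$''.

\subsection{Words and cusps}
Cutting $X$ along disjoint geodesics that join cusps gives a fundamental domain $F$ which is an ideal polygon with at least four sides. Its side pairings, called \emph{letters}, form a basis of $\Gamma$ together with its inverses. The letter $s$ labels the side $F\cap sF$. Fix $o$ in the interior of $F$. All words are reduced, so a word $v$ lists the sides crossed by the segment from $o$ to $vo$. Let $|v|$ be its number of letters, and put $\|v\|:=e^{d(o,vo)/2}$.

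A \emph{junction} $s|s'$ is a place between two consecutive letters. It is a left (right) \emph{corner} if the two sides crossed share an ideal vertex on the left (right). For a corner of given type, each of its letters determines the other. Inversion of words exchanges the two types.

A word is \emph{cuspidal} if all its junctions are corners of one type; this includes words with at most one letter. There are $O(1)$ cuspidal words of each length. A \emph{run} is a maximal cuspidal subword with at least two letters. We write $\pre v$ and $\suf v$ for the lengths of the longest cuspidal prefix and suffix of $v$, both being $1$ for the empty word. If a junction $x$ lies in a run which has $a$ letters before $x$ and $a'$ after it, put $\mu(x):=\min(a,a')$. Otherwise put $\mu(x):=1$.

A \emph{curve} $\gamma$ is a non-trivial conjugacy class, viewed as a cyclic word with $|\gamma|$ junctions. Let $\nu(\gamma)$ be the largest $j$ for which $\gamma$ is a $j$th power. If $\gamma$ is hyperbolic, $\ell(\gamma)$ is the length of its geodesic. A curve is parabolic exactly when all its junctions are corners of one type. In that case we regard it as a single run and \emph{define} $\ell(\gamma):=1$ and $\mu\equiv|\gamma|$.

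Cutting $\gamma$ at a junction $x$ gives a cyclically reduced word $w$. We put $\mu(w):=\mu(x)$ and $m(x):=\max(\pre w,\suf w)$.

\begin{lemma}\label{geom}
\begin{enumerate}
\item[(a)] $\|v\|\asymp|v|$ for non-empty cuspidal $v$.
\item[(b)] $\|v_1v_2\|\asymp\|v_1\|\|v_2\|/\mu(v_1|v_2)$ if $v_1v_2$ is reduced, and $e^{\ell(w)/2}\asymp\|w\|/\mu(w)$ if $w$ is cyclically reduced.
\item[(c)] The sum of $1/\mu(x)$ over all junctions is $O(\ell(\gamma))$ for a curve $\gamma$, and $O(1+\log\|v\|)$ for a word $v$.
\item[(d)] For a curve, $\sum_xm(x)/\mu(x)\lesssim|\gamma|\log(2|\gamma|)$.
\item[(e)] If $w$ is cyclically reduced and hyperbolic, the endpoints of its axis have visual distance $\gtrsim1/|w|$, seen from $o$, from the vertices of $F$.
\end{enumerate}
\end{lemma}
\begin{proof}
Place a vertex of $F$ at $\infty$ in the upper half plane. The sides ending at $\infty$ are vertical lines with spacing $\asymp1$. The orbit points in the polygons between them have height $\asymp1$, and all orbit points have height $O(1)$. Cuspidal words about this vertex record crossings of consecutive vertical lines. This gives (a). It also gives (e), because the runs of a hyperbolic curve have at most $|w|$ letters.

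A geodesic crossing two non-adjacent sides of $F$ passes within $O(1)$ of $o$. Now consider an axis, or a segment between orbit points, that crosses exactly $a\geq1$ vertical lines before $F$ and $a'\geq1$ after it. It has distance $\log\min(a,a')+O(1)$ from $o$. Thus the segment $[v_1^{-1}o,v_2o]$, respectively the axis of $w$, has distance $\log\mu+O(1)$ from $o$. This gives (b), the parabolic case being (a).

For (c), the junctions with $\mu=1$ correspond to orbit points within $O(1)$ of the geodesic, so there are $O(1)$ of them per unit length. The first and last junctions of a run are of this kind. A run of $m$ letters contributes $O(\log m)$ to the sum, while the geodesic spends time $2\log m-O(1)$ in the corresponding horoball. For (d), a run of $m$ letters contributes $O(m\log m)$, and each letter lies in at most two runs. Both statements are immediate for parabolic curves.
\end{proof}

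We use (b) by gluing words one junction at a time. The \emph{cost} of a junction is its value of $\mu$ in the word or curve just formed. For a curve $\gamma$ glued from boundedly many pieces $v_i$, in any order, $e^{-\ell(\gamma)/2}$ is comparable to $\prod\|v_i\|^{-1}$ times the product of the costs.

Let $|u|\geq2$. A new junction at an end of $u^{\pm1}$ is \emph{active} if it is a corner of the same type as the neighbouring junction inside $u^{\pm1}$. Inactive junctions cost $1$. Moreover,
\begin{equation}\label{active}
\text{if }s'\neq s^{-1},\text{ then at most one of }u|s'\text{ and }s|u^{-1}\text{ is active},
\end{equation}
since otherwise $s'$ and $s^{-1}$ would both continue the last run of $u$. In particular, suppose that $\alpha$ is obtained by cutting a curve at $x$ and that $u\alpha u^{-1}$ is reduced. Then, for $u$ of any length,
\begin{equation}\label{conj}
\frac1{\|u\alpha u^{-1}\|}\lesssim\frac{\min(\suf u,m(x))}{\|u\|^2\mu(x)}\,e^{-\ell(\alpha)/2}.
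\end{equation}

Next we distribute the length of a curve among its letters. On a hyperbolic curve, call a letter \emph{charged} if the junction before it has $\mu=1$. For a charged letter $p$, let $\omega(p)$ be the length of the geodesic from the crossing of $p$ to the crossing of the next charged letter. Put $\omega(p)=0$ for the other letters. On a parabolic curve put $\omega\equiv1/|\gamma|$.

Then $\sum_p\omega(p)=\ell(\gamma)$. The word between consecutive junctions with $\mu=1$ is cuspidal. If $|\gamma|\leq n$, the geodesic stays within $O(\log n)$ of $\Gamma o$ by (e). Hence, for $|\gamma|\leq n$ and any subword $u$,
\begin{equation}\label{omega}
\omega(p)\lessapprox\frac1{\mu(\text{junction before }p)},\qquad\sum_{p\in u}\omega(p)=2\log\|u\|+O(\log n).
\end{equation}

The \emph{winding} of a word or a curve is $\wind:=\sum\min(1,m/n^{0.9})$, where $m$ ranges over the lengths of its runs. Cutting or gluing at one junction changes it by $O(1)$. By (c), only $O(\ell)$ letters of a curve lie outside runs. So for a curve, or for a family of curves with all quantities added,
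\begin{equation}\label{heavy}
\ell\lessapprox L\ \text{ and }\ |\cdot|\geq n^{0.91}\quad\text{imply}\quad\wind\geq1.
\end{equation}

\begin{lemma}\label{sums}
Let $1\leq\Theta\leq n^{0.01}$, $1\leq R\leq n^{0.34}$ and $1\leq K\leq n$. Put $[u]:=\Theta^{2\wind(u)}\|u\|^{-2-1/R}$. Then
\[\sum_u[u]\lesssim R,\qquad\sum_{|u|\geq K}[u]\lessapprox\Theta^{O(1)}R^2/K.\]
If we sum only over non-cuspidal $u$ with $\pre u=i$ and $\suf u=j$, the first bound is multiplied by $\Theta^{O(1)}(ij)^{-2}$. So is the second, provided that $i+j\leq K/2$. The exponents $O(1)$ are absolute.
\end{lemma}
\begin{proof}
For $\Theta=1$, the first bound follows from $\#\{u:d(o,uo)\leq t\}\lesssim e^t$. In general $\Theta^{2\wind(u)}=\prod(1+\epsilon_m)$ over the runs, where $\epsilon_m\leq\Theta^2\min(1,m/n^{0.9})$. Expand the product, and cut $u$ at the first and last junction of each selected run. By Lemma~\ref{geom}, each selected run multiplies the bound by $O(R\sum_m\epsilon_mm^{-2})=o(1)$. This proves the first bound.

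The junctions with $\mu=1$ divide $u$ into cuspidal pieces $c$, and $\sum_c\min(1,|c|/K)\geq1$ if $|u|\geq K$. Writing $u=vcv'$, we bound the second sum by a constant times $\Theta^{O(1)}R^2\sum_m\min(1,m/K)m^{-2}$.

For the last assertions, delete the first $i-1$ and the last $j-1$ letters of $u$. The remaining word $u_0$ is non-empty, comes from $O(1)$ words $u$, and satisfies $\|u\|\asymp ij\|u_0\|$.
\end{proof}

\subsection{Counting geodesics and perpendiculars}
The prime geodesic theorem with a power saving~\cite{Hej} gives
\begin{equation}\label{pgt}
\sum_{\gamma\text{ hyperbolic},\ \ell(\gamma)\leq y}\frac{\ell(\gamma)e^{-\ell(\gamma)}}{\nu(\gamma)}=y+O(1).
\end{equation}
We also need a uniform version of the standard count of common perpendiculars; compare~\cite{PP}.

\begin{lemma}\label{perp}
There are $C,c>0$ with the following property. Let $I,J$ be geodesic segments of length at most $1$ within distance $\rho\geq1$ of $o$. Consider the $g\in\Gamma$ for which the geodesics through $I$ and $gJ$ have a common perpendicular with feet in $I$ and $gJ$ and length in $[1,t]$. Their number is
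\[\frac{|I||J|}{\pi A}e^t+O(e^{C\rho+(1-c)t}).\]
\end{lemma}
\begin{proof}
Identify $G=\mathrm{PSL}_2(\mathbb R)$ with the unit tangent bundle, so that $\Gamma\backslash G$ has volume $2\pi A$. Let $B\subset G$ be defined by the same condition. The geodesics at distance $d$ from a given one, with foot at $x$, have Liouville measure $\sinh d\,\mathrm dd\,\mathrm dx$ for each side and each orientation. Hence $B$ has volume $4|I||J|(\cosh t-\cosh1)$.

Multiplication on either side by an element $\epsilon$-close to the identity moves the feet and the length by $O(e^{C\rho}\epsilon)$. Relaxing or tightening the conditions by this amount gives sets $B^\pm$, whose volumes differ from that of $B$ by $O(e^{C\rho+t}\epsilon)$.

Let $\phi$ be a smooth bump of mass $1$ and radius $\epsilon$ at the identity coset. As in~\cite{GN}, unfolding shows that $\#(\Gamma\cap B)$ lies between the two integrals $\int_{B^\pm}\langle g\phi,\phi\rangle\,\mathrm dg$. By exponential decay of matrix coefficients, $\langle g\phi,\phi\rangle=(2\pi A)^{-1}+O(\epsilon^{-C}e^{-c'd(o,go)})$. Take $\epsilon=e^{-2C\rho-ct}$ with $c$ small, and enlarge $C$.
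\end{proof}

\subsection{Random matrix theory}
A \emph{multicurve} is a tuple $\bc=(\gamma_1,\dots,\gamma_k)$ of curves, with $k\geq0$. We extend $|\cdot|$, $\ell$ and $\wind$ additively and $\nu$ multiplicatively, and put
\[M(\bc):=\E\prod_i\Tr\chi(\gamma_i),\qquad\sideset{}{^*}\sum_{\bc}:=\sum_{k\geq0}\frac1{k!}\sum_{\gamma_1,\dots,\gamma_k}\frac1{\nu(\bc)}.\]

\begin{lemma}[Loop equation]\label{loop}
Fix a position $p$ of a letter in $\bc$. Then $M(\bc)=\sum\mathsf e\,M(\bc')$, summed over the following \emph{moves} $\bc\to\bc'$. The components not shown are unchanged, those shown are cyclically reduced as written, and $\alpha,\beta,\delta$ are non-empty.
\begin{enumerate}
\item[(P)] $(\delta,\delta^{-1})\to\emptyset$, where $p$ is the first letter of $\delta$. Here $\mathsf e=1$.
\item[(S)] $\alpha\beta\to(\alpha,\beta)$ or $(\alpha,\beta)\to\alpha\beta$, where $\alpha$ and $\beta$ begin with the same letter and $p$ is the first letter of $\alpha$. Here $\mathsf e=-1/n$.
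\item[(B)] $u\alpha u^{-1}\beta\to(\alpha,\beta)$ or $(u\alpha,u^{-1}\beta)\to\alpha\beta$, where $p$ is a letter of $u$. Here $\mathsf e=1/n$.
\item[(A)] $(\delta E,\delta^{-1})\to\alpha$, where $E=u\alpha u^{-1}$ with $u$ possibly empty, and $p$ is a letter of $\delta$ or of $\delta^{-1}$. Here $\mathsf e=1/n$. If $p$ is a letter of $\delta$ (of $\delta^{-1}$) other than its first, we require that $\delta$ and $E$ have different first (last) letters. This is automatic if $u$ is non-empty.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $w$ be the component containing $p$, read from $p$, and let $s$ be its first letter. Insert $Z\in\mathfrak u(n)$ at the front of $\Tr\chi(w)$, replace $\chi(s)$ by $e^{tZ}\chi(s)$, differentiate the expectation at $t=0$, and sum over an orthonormal basis of $\mathfrak u(n)$. By invariance of Haar measure, $nM(\bc)$ is a sum over the other occurrences of $s$, with sign $-$, and of $s^{-1}$, with sign $+$.

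The occurrences of $s$ give (S). An occurrence $w=sas^{-1}a'$ replaces $w$ by $(a,a')$, and cyclic reduction gives the first move in (B).

Suppose $s^{-1}$ occurs in another component. Read that component as $z^{-1}$, where $z$ begins with the corresponding $s$. The two components are replaced by $z^{-1}w$. If $z=w$, its trace is $n$ and we get (P). Otherwise remove the longest common prefix $u_2$, and then the longest common suffix $u_1$ of what remains, so that $w=u_2\alpha u_1$ and $z=u_2\beta^{-1}u_1$. If $\alpha$ and $\beta$ are non-empty, this is the second move in (B), with $u=u_1u_2$. If one of them is empty, it is (A), with $\delta=(u_1u_2)^{\pm1}$ and $E$ the other one. The requirement in (A) expresses the maximality of $u_2$.
\end{proof}

Moves never increase $|\bc|$. Given $\bc'$, a move into $\bc'$ is specified by the junctions $x,x'$ of $\bc'$ at which $\alpha,\beta$ begin, the words $u,\delta$, and $p$; we omit the data that do not occur in its type. With this convention,
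\begin{equation}\label{transpose}
\sideset{}{^*}\sum_{\bc}\sum_p\sum_{\text{moves from }\bc\text{ at }p}=\sideset{}{^*}\sum_{\bc'}\sum_{\text{moves into }\bc'}.
\end{equation}
Indeed, summing over curves with weight $1/\nu$ and over a marked position amounts to summing over cyclically reduced words. So both sides are sums over $p$, the displayed words, and the unchanged components.

\subsection{Spectral theory and Selberg's trace formula}
\begin{lemma}\label{density}
Let $n\geq3$ and let $c\in\Gamma$ generate the stabilizer of a cusp. The expected counting measure of the eigenangles of $\chi(c)$ has density at most $n$ on $[-\pi,\pi]$. In particular, almost surely $1$ is not an eigenvalue of any such $\chi(c)$, and $\Delta_\chi$ has discrete spectrum.
\end{lemma}
\begin{proof}
The law of $\chi$ does not depend on the basis of $\Gamma$. If $X$ has several cusps, $c$ belongs to a basis and $\chi(c)$ is Haar distributed. Otherwise $c$ is a product of $\mathsf g\geq1$ commutators of distinct basis elements, and Frobenius' formula gives $\E\Tr\pi(\chi(c))=(\dim\pi)^{1-2\mathsf g}$ for irreducible $\pi$.

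The function $\Tr U^m$ is a signed sum of the hook characters $(a+1,1^{a'})$ with $a+a'+1=m$ and $a'<n$. By Weyl's formula, their dimensions are at least $\binom{a+2}2$. Hence $\sum_{m\geq1}|\E\Tr\chi(c)^m|\leq2n$, and the density is at most $5n/2\pi$.
\end{proof}

Let $h(r)=\int g(y)e^{iry}\,\mathrm dy$ be even, entire and rapidly decreasing in horizontal strips. Selberg's trace formula \cite[Thm.~4.2, p.~314]{Hej} says that, almost surely,
\begin{equation}\label{selberg}
\sum_jh\Big(\sqrt{\lambda_j-\tfrac14}\Big)=\frac{nA}{4\pi}\int_{\mathbb R}rh(r)\tanh(\pi r)\,\mathrm dr+\sum_{\gamma\text{ hyp.}}\frac{\ell(\gamma)g(\ell(\gamma))\Tr\chi(\gamma)}{2\nu(\gamma)\sinh(\ell(\gamma)/2)}-g(0)\sum_{\text{cusps}}\log|\det(1-\chi(c))|.
\end{equation}
For any finite-dimensional unitary representation of $\Gamma$, the spectrum below $\frac14$ consists of eigenvalues $z(1-z)$ with $z\in(\frac12,1]$. Each such $z$ is a zero of the corresponding Selberg zeta function~\cite[Ch.~X]{Hej}.

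Let $\mathcal G$ be the class of real even $g\in C_c^\infty(\mathbb R)$ whose transforms satisfy $|h(r)|\leq C_a\exp(T|\Im r|-|r|^a)$ on $\mathbb C$, for some $T$ and all $a\in(0,1)$. It contains the function with transform
\[h_*(r)=\prod_{j\geq2}\frac{\sin(\epsilon_jr)}{\epsilon_jr},\qquad\epsilon_j=\frac1{j(\log j)^2}.\]

\section{Random matrix theory estimates}\label{random}
Fix $b\in[0.95,1)$ and put
\[W=n^b,\qquad\eta=\frac{1-b}4,\qquad\Lambda=n^{\eta/10},\qquad\Theta=n^\kappa,\qquad D=(\log n)^2,\]
where $\kappa>0$ is sufficiently small in terms of $b$. A curve is \emph{long} if $\ell\geq D$ and \emph{short} otherwise; parabolic curves are short. Put $\tl=\ell$ on long curves and $\tl=\Lambda$ on short ones, and extend $\tl$ additively. On each component put $\tom=\omega\,\tl/\ell$. The weight of a multicurve is
\[\Omega(\bc):=\Lambda^{-\#\{\text{short components}\}/2}\,\Theta^{\wind(\bc)}\,e^{-\ell(\bc)/2}.\]
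For a move $\bc\to\bc'$, we write $\ell,\tl$ for the lengths of $\bc$ and $\ell',\tl'$ for those of $\bc'$. Given $\bc'$ with $|\bc'|\leq W$, put
\[H:=\max(\tl',L),\qquad R:=\sqrt{n/H}.\]
Since $H\lesssim\Lambda W$, we have $n^\eta\leq R\lesssim L$.

\begin{definition}
A move is \emph{regular} if it is not of type (S), all components involved in it are long, and those of its data that occur satisfy
\[\|\alpha\|,\|\beta\|,\|u\|\geq e^{D/3},\qquad m(x),m(x'),|\delta|\leq n^{0.7},\qquad|u|\leq n^{0.8}.\]
\end{definition}

\subsection{Irregular moves}
\begin{lemma}\label{irregular}
Let $|\bc'|\leq W$. Summing over the irregular moves into $\bc'$ with $|\bc|\leq W$, we have
\[\sum|\mathsf e|\,\frac{\tom(p)}{\tl}\,\frac{\Omega(\bc)}{\Omega(\bc')}\,e^{-(\tl-\tl')/R}\leq\Lambda^{-1/3}.\]
The moves for which $\bc$ is a single short curve contribute at most $\Lambda^{-2}$.
\end{lemma}
\begin{proof}
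In this proof, $\preceq$ means inequality up to a factor $\Theta^{O(1)}$ with an absolute exponent; this absorbs constants and logarithms. All costs lie in $[1,n]$, so
\[\tl-\tl'=4\log\|u\|+4\log\|\delta\|+O(\Lambda),\qquad\wind(\bc)\leq\wind(\bc')+2\wind(u)+2\wind(\delta)+O(1).\]
Thus the winding factor and the exponential factor turn $\|u\|^{-2}$ into a quantity $\preceq[u]\|u\|^{-1/R}$, and likewise for $\delta$. Each short component of $\bc'$ involved in the move contributes a factor $\Lambda^{1/2}$. Also $\tom\lesssim\Lambda\omega$ and $\tl'\lesssim\Lambda\tl$.

For two junctions $x,x'$, let $\tau(x,x')$ be $(\|\alpha\|\|\beta\|)^{-1}$ times the product of $e^{\ell(\gamma)/2}$ over the one or two components $\gamma$ that contain them. Cutting first at $x$ and then at $x'$, Lemma~\ref{geom}(b),(c) gives, for each component $\gamma$ of $\bc'$,
\begin{equation}\label{tau}
\sum_{x'\in\gamma}\tau(x,x')\lessapprox\ell(\gamma)/\mu(x),
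\end{equation}
and the same holds with $x$ and $x'$ exchanged.

Consider a move (B) with $|u|\geq2$. Put $i=\pre u$, $j=\suf u$, $m=m(x)$ and $m'=m(x')$. By \eqref{active}, each end of $u$ carries at most one active junction. Glue the active junctions first, beginning at $x$. The first costs at most $\min(j,m)$. The second costs at most $m'+j$, and at most $i$ if $u$ is not cuspidal. Since $\min(j,m)(m'+j)\leq j(m+m')$, and we may equally begin at $x'$, we get
\begin{equation}\label{bridge}
e^{(\ell'-\ell)/2}\lesssim\frac{\tau(x,x')}{\|u\|^2}\,Q,\qquad Q:=\begin{cases}|u|(m+m')&u\text{ cuspidal},\\ \min\big(ij,\ (m+m')\min(i,j)\big)&\text{otherwise}.\end{cases}
\end{equation}

\emph{Case 1: type} (S), \emph{or type} (B) \emph{with $u$ cuspidal.} We claim that
\[\sum_p\omega(p)e^{(\ell'-\ell)/2}\lessapprox\tau(x,x')\frac{m+m'}{\max(1,|u|)}.\]
For $|u|\geq2$, this follows from \eqref{bridge} and \eqref{omega}. For (S), the junction before $\beta$ costs at most $m'$; we glue the junction before $p$ last, and $\omega(p)$ cancels its cost. For $|u|=1$, first form $u\alpha$ and $u^{-1}\beta$ at cost $1$, and then argue as for (S). By \eqref{tau} and Lemma~\ref{geom}(d), this case contributes $\preceq\Lambda^3W/n$.

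\emph{Case 2: type} (B) \emph{or} (A) \emph{with $u$ not cuspidal.} In (B), the sum $\sum_p\tom(p)$ is at most $\tl$ and at most $O(R+\log\|u\|)$. As $\tl'\leq\tl+O(\Lambda)$, it follows that $\sum_p\tom(p)/\tl\lesssim R\|u\|^{1/R}/\tl'$. For short $\gamma$ we have $\Lambda^{1/2}\ell(\gamma)\leq\tl(\gamma)$. So by \eqref{tau}, the factor $R/\tl'$ and the sum over $x'$ together give $\preceq R/\mu(x)$.

In (A), we use $\sum_p\tom(p)/\tl\leq1$ and apply \eqref{bridge} to $\delta E$, with $\beta=\delta$. The sum over $x'$ is then replaced by $\Sigma_\delta/\mu(x)$, where
\[\Sigma_\delta:=\sum_\delta\Theta^{2\wind(\delta)}\|\delta\|^{-1/R}e^{-\ell(\delta)}/\mu(\delta).\]
Parabolic $\delta$ contribute $\preceq1$ to this sum. On a hyperbolic curve, Lemma~\ref{geom}(c) lets us replace $1/\mu(\delta)$ by the weight $\omega$ of the first letter of $\delta$, which vanishes unless $e^{-\ell(\delta)}\asymp\|\delta\|^{-2}$. Hence these $\delta$ contribute $\preceq\sum[\delta]\lesssim R$.

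For both types, the total is therefore $\preceq\frac Rn\Sigma_x\Sigma_u$. Here $\Sigma_x\lesssim H$ is the sum of $1/\mu(x)$, with an extra factor $\Lambda^{1/2}$ on short components. The factor $\Sigma_u$ is the supremum, over the other data, of $\sum_u[u]Q$. Since $m,m'\leq n$, Lemma~\ref{sums} gives $\Sigma_u\preceq R$, even with no upper bound on $|u|$. As $R^2H=n$, the total is $\preceq1$.

Every irregular move lies in one of the following families, and each family has a saving over this total. In (B), the roles of $x$ and $x'$ can be exchanged.
\begin{enumerate}
\item[(i)] $x$ lies on a short component. Then $\Sigma_x\preceq\Lambda^{-1/2}H$.
\item[(ii)] $\|u\|<e^D$. Then $\Sigma_u\preceq1$, by Lemma~\ref{sums} with $D$ in place of $R$. This saves $1/R$. Outside this family, every component containing $u^{\pm1}$ is long.
\item[(iii)] $x,x'$ lie on one long component and $\|\alpha\|<e^{D/3}$. By Lemma~\ref{geom}(c), the sum over $x'$ is $\preceq1/\mu(x)$. Using $\sum_p\tom(p)/\tl\leq1$, the contribution is $\preceq HR/n=1/R$.
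\item[(iv)] $m(x)>n^{0.7}$, with $x$ on a long component. Then $\Sigma_x\preceq n^{0.3}$ by Lemma~\ref{geom}(d). This saves $n^{-1/30}$.
\item[(v)] $\delta$ is short or $|\delta|>n^{0.7}$. Then $\Sigma_\delta\preceq1+R^2n^{-0.7}\preceq1$. This saves $1/R$.
\item[(vi)] $|u|>n^{0.8}$ and $m,m'\leq n^{0.7}$. Split according to whether $i+j>n^{0.8}/2$. Lemma~\ref{sums} gives $\Sigma_u\preceq Rn^{-0.1}+R^2n^{-0.8}$. This saves $n^{-0.1}$.
\end{enumerate}

\emph{Case 3: type} (A) \emph{with $u$ empty or cuspidal.} By \eqref{conj}, the sum of $e^{\ell(\alpha)/2}/\|E\|$ over $x$ and $u$ is $\lessapprox\ell'$. Three junctions remain to be glued: $\delta|E$, $E|\delta$, and the one closing $\delta^{-1}$, which costs $\mu(\delta)$.

One of the three costs can be dropped. If $p$ is the first letter of $\delta$ or of $\delta^{-1}$, we glue the junction before $p$ last, and $\omega(p)$ cancels its cost. Otherwise $\delta$ and $E$ have different first letters or different last letters. Then either $\mu(\delta)=1$, or one of $\delta|E$ and $E|\delta$ is inactive.

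If $\delta$ is not cuspidal, any two of the costs have product at most $\pre\delta\cdot\suf\delta$. By Lemma~\ref{sums}, these moves contribute $\preceq\Lambda^2HR/n=\Lambda^2/R$. If $\delta$ is cuspidal, the product is at most $|\delta|W$, and $\sum_p\omega(p)\lessapprox1$. These moves contribute $\preceq\Lambda^3W/n$.

\emph{Case 4: type} (P). As in the estimate of $\Sigma_\delta$, short $\delta$ contribute $\preceq\Lambda^{-1}$. Long $\delta$ with $|\delta|>n^{0.7}$ contribute $\preceq R^2n^{-0.7}\lesssim n^{-1/30}$.

The four cases add up to $\preceq\Lambda^{-1/2}+\Lambda^3n^{-\eta}$. If $\bc$ is a single short curve, only Case 1 and family (ii) occur, and they give $\preceq\Lambda^3n^{-\eta}=\Lambda^{-7}$. Both claims follow when $\kappa$ is small.
\end{proof}

\subsection{Regular moves}
We view a hyperbolic curve $\gamma$ as a geodesic circle of length $\ell(\gamma)$ mapped to $X$. Feet of perpendiculars are points of this circle.

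\begin{lemma}\label{regular}
Suppose each component of $\bc'$ has at most $n$ letters. Consider the data $(x,x',u)$ of moves \textup{(B)} with $x,x'$ on long components and $\|\alpha\|,\|\beta\|,\|u\|\geq e^{D/3}$, with no bound on $|u|$. They correspond injectively to oriented common perpendiculars of long components. Every perpendicular of length at least $D$, whose feet are on different components or at least $D$ apart, arises in this way. If the perpendicular has length $d$, then
\[d=2\log\|u\|+O(\log n),\qquad e^{(\ell'-\ell)/2}=4e^{-d}(1+O(1/n)).\]
Up to $O(1)$, the curve $u\alpha u^{-1}\beta$ has length $\ell(\alpha)+\ell(\beta)+2d$. Up to $O(1)$, the curves $u\alpha$ and $u^{-1}\beta$ have lengths $a+d$ and $a'+d$, where $a,a'$ are the lengths of the two arcs between the feet.
\end{lemma}
\begin{proof}
The data describe two axes in the Cayley tree which are disjoint and joined by the path $u$ from $x'$ to $x$. In $\mathbb H$, one axis crosses $F$ and the other crosses $uF$. The second lies beyond a side of $F$ which the first does not cross. By Lemma~\ref{geom}(e), the half plane beyond that side projects to the first axis within $O(\log n)$ of $o$. So the feet of the common perpendicular are within $O(\log n)$ of $o$ and of $uo$.

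Conversely, if two axes share a vertex in the tree, their distance in $\mathbb H$ is $O(\log n)$. This proves the correspondence and the formula for $d$.

The new curves are homotopic to broken geodesics with four right angles in all, whose pieces have length at least $D/2$. A translation by $t$ has matrix $e^{t/2}\operatorname{diag}(1,e^{-t})$, and a rotation by a right angle has upper left entry $1/\sqrt2$. Taking traces, we see that each right angle shortens the closed geodesic by $\log2+O(1/n)$.
\end{proof}

Give each perpendicular of length $d$ the mass $4e^{-d}$. Let $I,J$ be arcs of length at most $1$ on long components, and let $j\geq D/2$. By Lemma~\ref{perp} with $\rho=O(\log n)$,
\begin{equation}\label{mass}
\text{the perpendiculars from $I$ to $J$ with $d\in[j,j+1)$ have total mass }\frac4{\pi A}|I||J|+O(1/n).
\end{equation}
Regular moves (A) are described in the same way, after adding the curve $\delta$ to $\bc'$. They carry the further factor $e^{-\ell(\delta)}/\nu(\delta)$.

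\subsection{A bound on the moments}
\begin{proposition}\label{apriori}
For each $\epsilon\in(0,\frac14]$ there are $t\in(0,1)$ and $K\geq1$ such that, for large $n$,
\[\sideset{}{^*}\sum_{|\bc|\leq W}t^{k(\bc)}\psi(\tl(\bc))\,\Omega(\bc)\,|M(\bc)|\leq2,\qquad\psi(y):=(1+y)^{-\epsilon}e^{-K(1+y/L)^{3/2}}.\]
Here $k(\bc)$ is the number of components.
\end{proposition}
\begin{proof}
The sum is finite, and the empty multicurve contributes at most $1$. For every other $\bc$, average the loop equation over $p$ with weights $\tom(p)/\tl$, and apply \eqref{transpose}. It suffices to show that, for each $\bc'$,
\[\sum_{\text{moves into }\bc',\ |\bc|\leq W}|\mathsf e|\,\frac{\tom(p)}{\tl}\,t^{k(\bc)-k(\bc')}\,\frac{\psi(\tl)\,\Omega(\bc)}{\psi(\tl')\,\Omega(\bc')}\leq\frac12.\]
Since $n\asymp L^3$, we have $\psi(\tl'+y)\leq\psi(\tl')e^{-cKy/R}$ for $y\geq0$, with $c=c(X)>0$. If $\tl<\tl'$, the difference is $O(\Lambda)$ and $\psi(\tl)\lesssim\Lambda^\epsilon\psi(\tl')$. So when $cK\geq1$, the irregular moves contribute $o(1)$ by Lemma~\ref{irregular}.

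A regular move changes $\wind$ by $O(n^{-0.1})$ and involves no short curves. We use \eqref{omega}, \eqref{pgt}, \eqref{mass} and Lemma~\ref{regular}. With constants depending only on $X$, the regular moves of types (B), (A) and (P) contribute at most
\[\frac{C\tl'}{tn}\int_0^\infty ye^{-cKy/R}\,\mathrm dy\leq\frac{C'}{tK^2},\qquad\frac{C\tl'}n\Big(\frac RK\Big)^2\leq\frac{C}{K^2},\qquad Ct^2\int_0^\infty\frac{(1+\tl')^\epsilon\,\mathrm dy}{(1+\tl'+2y)^{1+\epsilon}}\leq\frac{Ct^2}\epsilon,\]
respectively. Choose $t$ small, and then $K$ large.
\end{proof}

\begin{corollary}\label{bounds}
Fix $T\geq1$ and $\epsilon>0$, and put $\sigma:=(\log n)^{2/3}/L$.
\begin{enumerate}
\item[(a)] The sum of $\Omega(\bc)|M(\bc)|/\nu(\bc)$ over the $k$-tuples with $|\bc|\leq W$ and $\tl(\bc)\leq TL$ is at most $C^{k+1}k!\,n^\epsilon$, with $C$ independent of $k$ and $n$.
\item[(b)] The sum of $\Theta^{\wind(\gamma)}e^{-(1/2+\sigma)\ell(\gamma)}|M(\gamma)|/\nu(\gamma)$ over all curves with $|\gamma|\leq W$ and $\ell(\gamma)\leq TL\log n$ is at most $n^{o(1)}$.
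\end{enumerate}
\end{corollary}
\begin{proof}
Part (a) is immediate. For long curves in (b), note that $K(1+\ell/L)^{3/2}\leq\sigma\ell+O(\sqrt{\log n})$ in the stated range. For short curves, the summand exceeds $\Omega|M|/\nu$ by a factor at most $\Lambda^{1/2}$. One application of the loop equation, the last assertion of Lemma~\ref{irregular} and part (a) bound their total by $O(\Lambda^{1/2-2}n^\epsilon)$.
\end{proof}

\subsection{The limit of the moments}
Let $\phi$ be a Lipschitz function on $[0,\infty)^k$ which vanishes when $|y|:=\sum y_i\geq T$. Put
\[\cM_n(\phi):=\sum_{\substack{\gamma_1,\dots,\gamma_k\text{ long}\\|\bc|\leq W}}M(\bc)\,\phi\Big(\frac{\ell(\gamma_1)}L,\dots,\frac{\ell(\gamma_k)}L\Big)\prod_{i=1}^k\frac{\ell(\gamma_i)e^{-\ell(\gamma_i)/2}}{L\,\nu(\gamma_i)}.\]
For $k=0$, $\phi$ is a constant and $\cM_n(\phi)=\phi$. For $k\geq1$ and $2\leq i\leq k$, define the following functions of $k+1$, $k-1$ and $k-2$ variables, where $\hat y$ denotes the variables other than $y_1$ and $y_i$:
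\begin{align*}
\mathcal A\phi(a,a',y_2,\dots,y_k)&=\int_0^\infty s\,\phi(a+a'+2s,y_2,\dots,y_k)\,\mathrm ds,\\
\mathcal B_i\phi(a,\hat y)&=\frac12\int_0^\infty\!\!\int_0^\infty y_i\min\Big(y_1,y_i,\frac{y_1+y_i-a}2\Big)_+\phi(y)\,\mathrm dy_1\mathrm dy_i,\\
\mathcal C_i\phi(\hat y)&=\int_0^\infty s\,\phi|_{y_1=y_i=s}\,\mathrm ds.
\end{align*}
Let $\cK\phi$ be the formal sum $\mathcal A\phi+\sum_i(\mathcal B_i\phi+\mathcal C_i\phi)$, and let $\cK$ annihilate constants. We write $(\cdot)_0$ for the constant part of a formal sum.

\begin{proposition}\label{limit}
As $n\to\infty$, $\cM_n(\phi)\to\cM(\phi):=\sum_{j\geq0}(\cK^j\phi)_0$.
\end{proposition}
\begin{proof}
Let $\|\phi\|$ be the sum of the supremum of $|\phi|$ and its largest Lipschitz constant in a single variable. We first show that, for $1\leq k\leq\log n$,
\begin{equation}\label{recursion}
|\cM_n(\phi)-\cM_n(\cK\phi)|\leq C^kk!\,n^{-\kappa/2}\|\phi\|.
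\end{equation}
Write the factor $\ell(\gamma_1)$ as $\sum_p\omega(p)$, and apply the loop equation at $p$. Here $H\asymp R\asymp L$ and $\omega(p)/L\leq T\tom(p)/\tl$. So the irregular moves are absorbed in the error, by Lemma~\ref{irregular} and Corollary~\ref{bounds}(a).

A regular move changes $|\bc|$ by $O(n^{0.8})$. Replacing the condition $|\bc|\leq W$ by $|\bc'|\leq W$ therefore affects only those $\bc'$ with $\wind(\bc')\geq1$, by \eqref{heavy}. For these, the weight $\Omega$ provides a saving of $\Theta^{-1}$.

Now fix $\bc'$. By \eqref{omega} and Lemma~\ref{regular}, $\sum_p\omega(p)$ equals $d+O(\log n)$ in (B), and $\ell(\delta)+O(\log n)$ in (A). We replace the sums over perpendiculars by integrals using \eqref{mass}, and the sums over $\delta$ by integrals using \eqref{pgt}. The resulting errors, relative to the trivial bound, are as follows.
\begin{itemize}
\item Discretization, perpendiculars shorter than $D$, and feet closer than $D$ give an error $\lessapprox1/L$.
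\item Perpendiculars excluded by the bounds on $m(x),m(x'),|u|$ give an error $\lessapprox n^{-1/30}\Theta^{O(1)}$. This follows from (iv) and (vi) in the proof of Lemma~\ref{irregular}, which did not use an upper bound on $|u|$.
\item Short curves $\delta$ change \eqref{pgt} by $O(D)$. Those with $|\delta|>n^{0.7}$ change it by $\lessapprox L^3n^{-0.7}\lesssim Ln^{-1/30}$, as one sees by cutting at a junction with $\mu=1$ and using Lemma~\ref{sums}.
\end{itemize}

Since $4/(\pi An)=L^{-3}$, the main terms are as follows, with $s=d/L$. The first move in (B) gives $\mathcal A\phi$, and (P) gives $\mathcal C_i\phi$. The remaining moves join $\gamma_1$ and $\gamma_i$ into a curve of length $aL$. Among these, (B) gives
\[\int_0^a\!\!\int_0^\infty s\,y_i\,\phi\,\mathrm ds\,\mathrm dv\qquad\text{at }(y_1,y_i)=(v+s,\ a-v+s).\]
Type (A) gives $\int_0^\infty\!\int_0^\infty v\,y_i\,\phi\,\mathrm ds\,\mathrm dv$, once at $(y_1,y_i)=(v+a+2s,v)$ and once at $(y_1,y_i)=(v,v+a+2s)$. Each substitution has Jacobian $2$. The three images are the regions on which the three entries of the minimum in $\mathcal B_i$ are respectively smallest, so the three integrals add up to $\mathcal B_i\phi$. Summing the errors over $\bc'$ by Corollary~\ref{bounds}(a) proves \eqref{recursion}.

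We now iterate. Each of $\mathcal A,\mathcal B_i,\mathcal C_i$ multiplies $\|\phi\|$ by at most $C_T$. Its kernel is at most $C_T$ times the decrease in $|y|$. Hence
\begin{equation}\label{volterra}
|\phi|\leq\frac{(T-|y|)_+^j}{j!}\quad\text{implies}\quad|\mathcal A\phi|,\ |\mathcal B_i\phi|,\ |\mathcal C_i\phi|\leq C_T\frac{(T-|y|)_+^{j+2}}{(j+2)!}.
\end{equation}
Give a term in $k'$ variables the weight $k'!$. One application of $\cK$ multiplies this weight by at most $k'+3$. So for fixed $k$, the terms of $\cK^j\phi$ have total weight at most $C^{j+1}j!$. By \eqref{volterra}, $|(\cK^j\phi)_0|\leq C^{j+1}/j!$, and the series converges.

Iterating \eqref{recursion} $J$ times, and bounding the last term by Corollary~\ref{bounds}(a) with $\epsilon=\kappa/4$, we get
\[\Big|\cM_n(\phi)-\sum_{j<J}(\cK^j\phi)_0\Big|\leq C^JJ!\,n^{-\kappa/2}+C^Jn^{\kappa/4}/J!.\]
Let $J$ be the least integer with $J!\geq n^{\kappa/3}$. Then $C^J=n^{o(1)}$, and both terms tend to $0$.
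\end{proof}

\subsection{Comparison with the GUE}
Let $\mathbf H$ be an $N\times N$ GUE matrix with $\E|\mathbf H_{ij}|^2=1/N$, and write its eigenvalues as $2\cos\theta_j$. In this subsection $L=N^{1/3}$. For $l\geq1$, put $X_l:=\sum_j2\cos(l\theta_j)+N\mathbf 1_{l=2}$.

\begin{proposition}\label{gue}
For $\phi$ as above, $L^{-k}\sum_{l_1,\dots,l_k\geq1}\phi(l/L)\,\E\prod_iX_{l_i}\to\cM(\phi)$ as $N\to\infty$.
\end{proposition}
\begin{proof}
Define polynomials $U_l$ by $U_l(2\cos\theta)=\sin((l+1)\theta)/\sin\theta$. For $l\geq1$ we have $\Tr U_l(\mathbf H)=X_l+X_{l-2}+\cdots$, the sum running over positive indices. Moreover,
\[xU_{l-1}=U_l+U_{l-2},\qquad\frac{U_{l-1}(x)-U_{l-1}(y)}{x-y}=\sum_{i+j=l-2}U_i(x)U_j(y),\qquad U_{l-1}U_{l'-1}=\sum_{0\leq j<\min(l,l')}U_{l+l'-2-2j},\]
and $2\cos l\theta$ has derivative $lU_{l-1}$ with respect to $x=2\cos\theta$. Integrate by parts in the first factor $\mathbf H$ of $\E[\Tr(\mathbf HU_{l_1-1}(\mathbf H))\prod_{i\geq2}X_{l_i}]$. Writing $\Pi_i=\prod_{j\neq1,i}X_{l_j}$, we obtain
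\begin{align*}
\E\prod_iX_{l_i}={}&\frac1N\sum_{\substack{a,a',d\geq1\\a+a'+2d=l_1}}d\,\E\Big[X_aX_{a'}\prod_{i\geq2}X_{l_i}\Big]+\sum_{i\geq2}l_i\mathbf 1_{l_1=l_i}\,\E\Pi_i\\
&+\frac1N\sum_{i\geq2}\ \sum_{\substack{a\geq1\\a\equiv l_1+l_i\ (2)}}l_i\min\Big(l_1,l_i,\frac{l_1+l_i-a}2\Big)_+\E[X_a\Pi_i].
\end{align*}
This recursion lowers $\sum l_i$, so it terminates. Thus the quantity in the statement equals $\sum_j(\cK_N^j\phi)_0$, where $\cK_N$ is a Riemann sum for $\cK$ of mesh $1/L$. The parity condition produces the factor $\frac12$ in $\mathcal B_i$. The function $(T-y)_+^j$ is non-increasing, so \eqref{volterra} also holds for the Riemann sums, with a larger constant. The result follows by dominated convergence in $j$.
\end{proof}

\section{Geodesics that wind into the cusps}\label{cusp}
Put $a_j:=L^2(\lambda_j-\frac14)$. For $g\in\mathcal G$, define the real random variable
\[Z_n(g):=\sum_{\gamma\text{ long},\ |\gamma|\leq n^{0.92}}\frac{\ell(\gamma)e^{-\ell(\gamma)/2}}{L\,\nu(\gamma)}\,g\Big(\frac{\ell(\gamma)}L\Big)\Tr\chi(\gamma).\]
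In this section we prove the following.

\begin{proposition}\label{trunc}
If $g\in\mathcal G$ has transform $h$, then
\[\sum_jh(\sqrt{a_j})e^{-a_j/L}=\frac1\pi\int_{\mathbb R}r^2h(r)\,\mathrm dr+Z_n(g)+o_P(1).\]
\end{proposition}

\subsection{The transfer operator}\label{transfer}
A \emph{state} is a non-cuspidal word $s_-ss_+$ of three letters. A letter is a \emph{pivot} if it forms a state with its two neighbours. A curve has a pivot exactly when it is hyperbolic. It has $O(\ell)$ pivots, because the junction before a pivot has $\mu=1$.

A \emph{syllable} is the cuspidal word from one pivot up to, but not including, the next, together with the states of these two pivots. A \emph{path} is a sequence of syllables with matching states. Closed paths are hyperbolic curves read from a pivot.

Use the disc model centred at $o$. For a state $\varsigma=s_-ss_+$, take the boundary arc beyond the side $s$ of $F$. Shrink it slightly at an endpoint shared with the previous side crossed, and enlarge it slightly at an endpoint shared with the next side crossed. No endpoint is of both kinds. Let $B_\varsigma\subset\mathbb C$ be the round disc that meets the unit circle orthogonally along this arc.

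Let $v$ be a non-empty path from $\varsigma$ to $\varsigma'$. Then $vB_{\varsigma'}$ lies in a fixed compact subset of $B_\varsigma$. It is enough to see this for a syllable. There, either the two original arcs are strictly nested, or they share one endpoint, at which the outer arc was enlarged and the inner one shrunk.

The zero and the pole of $v$ lie in the disc bounded by the side preceding the final pivot, and so they stay away from $B_{\varsigma'}$. Hence $J_v(\zeta)=\zeta v'(\zeta)/v(\zeta)$, which equals $|v'|$ on the circle, has modulus $\asymp\|v\|^{-2}$ and bounded argument on a neighbourhood of $\overline{B_{\varsigma'}}$.

Let $P_z(v)$ be the transpose of the matrix of $f\mapsto J_v^z\,(f\circ v)$, from the Hardy space $H^2(B_\varsigma)$ to $H^2(B_{\varsigma'})$, in the monomial bases. Extend it by zero to the direct sum over all states. Then $P_z(v_1)P_z(v_2)=P_z(v_1v_2)$ if the states match, and the product vanishes otherwise. Cauchy's estimates and the holomorphic fixed point formula give, for a fixed $\varrho<1$,
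\begin{equation}\label{P}
|P_z(v)_{ij}|\lesssim\varrho^{i+j}e^{C|z|}\|v\|^{-2\Re z},\qquad\Tr P_z(v)=\frac{e^{-z\ell(v)}}{1-e^{-\ell(v)}}\quad\text{for closed }v.
\end{equation}
Let $\iota=\operatorname{diag}(\varrho^{j/2})$, which is Hilbert--Schmidt. For $\Re z>\frac12$ put
\[\cL:=\sum_{v\text{ syllable}}P_z(v)\otimes v,\]
to be evaluated in a unitary representation of $\Gamma$.

All but finitely many syllables fall into finitely many families $(c^mv_0)_{m\geq0}$. In each family, $c$ generates a cusp stabilizer and the two states are fixed. Choose a smooth non-decreasing $\rho$ which is $0$ on $(-\infty,1]$ and $1$ on $[2,\infty)$. For a large integer $Y$, put
\[\cT_Y:=\sum_{\text{families}}\sum_m\rho(m/Y)P_z(c^mv_0)\otimes c^mv_0,\qquad\cL_Y:=\cL-\cT_Y.\]
In a coordinate in which $c$ is a translation, $v_0B_{\varsigma'}$ is bounded and $B_\varsigma$ is a neighbourhood of $\infty$. So $P_z(c^mv_0)$ extends holomorphically to large $m$ in a sector, with the bound \eqref{P}, and each derivative in $m$ gains a factor $1/m$. Summation by parts gives, for $|\vartheta|\leq\pi$ and $\frac12<\Re z\leq1$,
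\[\Big\|\sum_m\rho(m/Y)\,\iota^{-1}P_z(c^mv_0)e^{im\vartheta}\Big\|_{\HS}\lesssim\frac{N(z,\vartheta)}{(1+Y|\vartheta|)^3},\qquad N(z,\vartheta):=e^{C|z|}\min\Big(\log\frac4{|\vartheta|},\frac1{\Re z-\frac12}\Big).\]

The polynomial $\varphi(t):=Y^{-1}\sum_{Y\leq j<2Y}e^{-j/Y}t^j$ satisfies $|\varphi(e^{i\vartheta})|\asymp(1+Y|\vartheta|)^{-1}$. Let $\Pi,\Pi'$ be the projections to the initial and final state of a family. Let $\cD_1$ be the row with entries $\Pi\iota\otimes\varphi(c)$, and $\cD_2$ the column with entries $\Pi'\otimes\varphi(c)v_0$, both indexed by the families. For every $Y'\geq Y$ we then have
\begin{equation}\label{factor}
\cT_{Y'}=\cD_1\cS_{Y'}\cD_2,\qquad\|\cS_{Y'}(\vartheta)\|_{\HS}\lesssim\frac{N(z,\vartheta)}{1+Y'|\vartheta|}.
\end{equation}
Here $\cS_{Y'}$ is block diagonal with respect to the families and the eigenvectors of $c$, and $\cS_{Y'}(\vartheta)$ is its block at an eigenvector with eigenvalue $e^{i\vartheta}$.

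For $k\geq0$, each entry of $\cD_2\cL_Y^k\cD_1$ has the form $\sum_Vb_V\otimes V$, with
\begin{equation}\label{gapwords}
V=c^jv_0\,w\,c'^{\,j'},\qquad Y\leq j,j'<2Y,\qquad\|b_V\|_{\HS}\lesssim e^{C|z|}Y^{-2}\|w\|^{-2\Re z}.
\end{equation}
Here $w$ is a path of $k$ syllables, each with $O(Y)$ letters. The word $V$ is reduced. It contains a pivot, so it is not cuspidal, and its pivots determine $j,w,j'$. Also $\pre V,\suf V\geq Y$ and $\|V\|\lesssim Y^2\|w\|$.

\subsection{Bounds on random operators}
For the rest of this section we evaluate in $\chi$, and $W,\Theta,\kappa$ refer to $b=0.95$. Put
\[\sigma=\frac{(\log n)^{2/3}}L,\qquad Y=\lfloor Wn^{-\kappa/20}\rfloor,\qquad\mathcal I=\{\tfrac12+\sigma+ir:|r|\leq(\log n)^{2/3}\}.\]
On $\mathcal I$ we have $e^{C|z|}=n^{o(1)}$.

\begin{lemma}\label{second}
Let $b_V$ be deterministic operators with $\|b_V\|_{\HS}\leq\|V\|^{-1-2\sigma}$, indexed by the words with $|V|\leq W/2$ and $\log\|V\|=O(L\log n)$.
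\begin{enumerate}
\item[(a)] $\E\|\sum_V\Theta^{\wind(V)}b_V\otimes\chi(V)\|_{\HS}^2\leq n^3$.
\item[(b)] Suppose that $b_V=0$ unless $V$ is non-cuspidal and $\pre V,\suf V\geq Y$. Then $\E\|\sum_Vb_V\otimes\chi(V)\|_{\HS}^2\leq n^{-0.9\kappa+o(1)}$.
\end{enumerate}
\end{lemma}
\begin{proof}
We begin with (b). The set of allowed words is closed under inversion, so the expectation is at most
\[Y^{-2}\sum_{V,V'}\frac{\pre V\cdot\pre V'}{(\|V\|\|V'\|)^{1+2\sigma}}\,|\E\Tr\chi(VV')|.\]
By Lemma~\ref{sums}, the terms with $VV'=1$ give $\lessapprox nL/Y^2$.

For the other terms, write $V=E_1u^{-1}$ and $V'=uE_2$, where $E=E_1E_2$ is reduced and non-empty. Put $j=\suf u$ and $m=\max(\suf E_1,\pre E_2)$. By \eqref{active},
\[\frac1{\|V\|\|V'\|}\lesssim\frac{Q}{\|E\|\,\mu(E_1|E_2)\,\|u\|^2},\]
where $Q\leq\min(j,m)$ is the cost of attaching $u^{\pm1}$, and $\mu=1$ if $E_1$ or $E_2$ is empty. Fix $E$ and sum over the cut and over $u$. There are two cases.

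Suppose that $\pre V\leq2\pre E$. If $u$ is not cuspidal, then $Q\pre V'\leq j\pre u$. If $u$ is cuspidal, then $Q\pre V'\leq\min(j,m)(j+m)\leq2jm$. By Lemmas~\ref{geom} and~\ref{sums}, these terms give $\lessapprox(L^2+W)\pre E/\|E\|$.

Suppose that $\pre V>2\pre E$. Then $E_1$ is cuspidal, the first run of $V$ contains at least two letters of $u^{-1}$, and $\pre V\leq2j$. Either $E_1$ is empty or $E_1|u^{-1}$ is the active junction, so $Q\leq\pre E$. The sum of $1/\mu$ over such cuts is $\lessapprox1$. Using $\pre V'=\pre u$ for non-cuspidal $u$, and $\pre V'\leq W$ otherwise, we get the same bound.

Next write $E=v\alpha v^{-1}$, where $\alpha$ is obtained by cutting a curve $\gamma$ at $x$. Then $\pre E=\pre v$ if $v$ is not cuspidal, and $\pre E\leq2|v|+m(x)$ otherwise. By \eqref{conj} and the same lemmas,
\[\sum_{E\in\gamma}\frac{\pre E}{\|E\|}\lessapprox(L^2+|\gamma|)\frac{e^{-\ell(\gamma)/2}}{\nu(\gamma)},\]
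the sum being over the words $E$ that occur. By \eqref{heavy}, $L^2+|\gamma|\lesssim W\Theta^{\wind(\gamma)-1}$. Also $(\|V\|\|V'\|)^{-2\sigma}\lesssim e^{-\sigma\ell(\gamma)}$. Corollary~\ref{bounds}(b) now bounds the expectation by $n^{o(1)}(nL+W^2/\Theta)/Y^2$, which proves (b).

For (a), repeat the computation without the factor $Y^{-2}$, using
\[\wind(V)+\wind(V')\leq\wind(\gamma)+2\wind(u)+2\wind(v)+O(1).\]
Lemma~\ref{sums} and Corollary~\ref{bounds}(b) allow for these weights. The terms with $VV'=1$ are bounded directly by Lemma~\ref{sums}. The result is at most $n^{o(1)}\Theta^{O(1)}(nL+W^2)$.
\end{proof}

Let $(\cL_Y^k)^\flat$ be the part of $\cL_Y^k$ supported on words with at most $W/4$ letters.

\begin{lemma}\label{tail}
Put $\epsilon=\kappa/40$ and fix $C_0$. A.a.s., for all $z\in\mathcal I$ and $k\leq C_0L$, the trace norm of $\cL_Y^k-(\cL_Y^k)^\flat$ is at most $\exp(-n^\epsilon)$.
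\end{lemma}
\begin{proof}
Multiply each syllable $v$ in $\cL_Y$ by $\xi^{|v|}$, where $|\xi|\leq e^{1/Y}$. The runs of a path $w$ have $O(Y)$ letters, and $Y\geq n^{0.9}$. Hence $|\xi|^{|w|}\lesssim e^{C\wind(w)}\leq\Theta^{\wind(w)}$.

Apply Lemma~\ref{second}(a) to $\iota^{-1}(\cL_Y^k)^\flat$ and to its derivatives in $r$ and $\arg\xi$, each of which costs a factor $O(n)$. Sobolev's inequality, Markov's inequality and the maximum principle then give the following. A.a.s., $(\cL_Y^k)^\flat$ has trace norm at most $n^C$ for all $1\leq k\leq C_0L$, $z\in\mathcal I$ and $|\xi|\leq e^{1/Y}$.

On this event, we show by induction on $i$ that the claimed bound holds for $k\leq\min(n^{i\epsilon},C_0L)$ and $|\xi|\leq\exp(2^{-i}/Y)$. For $i=0$ the difference vanishes. Suppose the claim holds for $i$, and let $k\leq\min(n^{(i+1)\epsilon},C_0L)$. On the circle $|\xi|=\exp(2^{-i}/Y)$, the operator $\cL_Y^k$ is a product of $O(n^\epsilon)$ factors, each of trace norm at most $2n^C$. Since $W/Y\geq n^{2\epsilon}$, Cauchy's estimates bound its terms of degree greater than $W/4$, on $|\xi|\leq\exp(2^{-i-1}/Y)$, by
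\[\exp\big(O(n^\epsilon\log n)-2^{-i-3}n^{2\epsilon}\big).\]
This completes the induction, which has at most $1/\epsilon$ steps. Finally, set $\xi=1$.
\end{proof}

For an integer $e\geq0$, put $G_e(z):=\sum_{2^e\leq k+1<2^{e+1}}\cD_2\cL_Y^k\cD_1$.

\begin{corollary}\label{gaps}
Fix $C_0$. A.a.s., for all $2^e\leq C_0L$ and all $z=\frac12+\sigma+ir\in\mathcal I$,
\[\|G_e(z)\|_{\HS}\leq n^{-0.3\kappa}\exp\big(n^{-0.1\kappa}2^e|r|\big).\]
\end{corollary}
\begin{proof}
By Lemma~\ref{tail}, we may replace $\cL_Y^k$ by $(\cL_Y^k)^\flat$. Differentiation in $r$ multiplies the bound in \eqref{gapwords} by $O(2^e\log n)$. So Lemma~\ref{second}(b) bounds the second moments of both $G_e$ and $2^{-e}\partial_rG_e$ by $n^{-0.9\kappa+o(1)}$. Sobolev's inequality on intervals of length $2^{-e}$ gives
\[\E\sup_{z\in\mathcal I}\frac{\|G_e(z)\|_{\HS}^2}{(1+2^e|r|)^2}\leq n^{-0.9\kappa+o(1)}.\]
There are $O(\log n)$ values of $e$. Hence a.a.s.\ $\|G_e\|_{\HS}\leq n^{-0.4\kappa}(1+2^e|r|)$ for all of them, which implies the claim.
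\end{proof}

\subsection{Proof of Proposition~\ref{trunc}}
Let $h_n(r)=h(r)e^{-r^2/L}$. It is the transform of the convolution $g_n$ of $g$ with a Gaussian of variance $2/L$. Apply \eqref{selberg} to $h_n(Lr)$. Since $nA/(4L^3)=1/\pi$, the first term on the right tends to $\frac1\pi\int r^2h(r)\,\mathrm dr$.

\emph{The parabolic term.} It is a sum of terms $O(1/L)\log|\det(1-\chi(c))|$. Expand the logarithm as $-\Re\sum_m\Tr\chi(c^m)/m$. By Corollary~\ref{bounds}(a), the sum over $m\leq n^{0.9}$ has second moment at most $\Lambda n^{o(1)}$. The tail of $\sum e^{im\vartheta}/m$ has $L^1$ norm $\lessapprox n^{-0.9}$, so by Lemma~\ref{density} the rest has expected modulus $\lessapprox n^{0.1}$. Thus the parabolic term is $o_P(1)$.

\emph{Two reductions.} The hyperbolic term is $\sum_\gamma\mathsf a(\gamma)\Tr\chi(\gamma)$, where
\[\mathsf a(\gamma)=\frac{\ell\,g_n(\ell/L)}{2L\nu\sinh(\ell/2)}.\]
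For a suitable constant $T_1$, we have $|g_n(\ell/L)|\lesssim e^{-2\ell}$ when $\ell\geq T_1L$. So these geodesics contribute $o(1)$ in absolute value, and their terms may be added or removed freely. The other geodesics have at most $K_1=C_0L$ syllables, for a suitable $C_0$.

Next, let $\zeta(\gamma)\in[0,1]$ be deterministic. Suppose that it vanishes for $|\gamma|>n^{b'}/2$, where $b'<1$ is fixed, and equals $1$ when $|\gamma|\leq n^{0.92}$ and $\ell\leq T_1L$. Then
\begin{equation}\label{zeta}
\sum_\gamma\zeta(\gamma)\mathsf a(\gamma)\Tr\chi(\gamma)=Z_n(g)+o_P(1).
\end{equation}
Indeed, $\|g_n-g\|_\infty\lesssim1/L$. So for $\ell\leq T_1L$ the coefficients of the two sums differ by $\lessapprox e^{-\ell/2}/(L\nu)$, except on long curves with $|\gamma|>n^{0.92}$. On those, they differ by $O(e^{-\ell/2}/\nu)$, and $\wind\geq1$ by \eqref{heavy}. By Corollary~\ref{bounds}(a), with $k=2$ and exponent $\max(b',0.95)$, both parts of the difference tend to $0$ in $L^2$.

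\emph{Fourier inversion.} With $z=\frac12+\sigma+ir$, we have
\[\mathsf a(\gamma)=\frac1{\nu(\gamma)}\int_{\mathbb R}\Phi(r)\frac{e^{-z\ell}}{1-e^{-\ell}}\,\mathrm dr,\qquad\Phi(r)=\frac L{2\pi i}\,h_n'\big(L(r-i\sigma)\big).\]
Since $g\in\mathcal G$, for each fixed $a<1$ we have
\begin{equation}\label{Phi}
|\Phi(r)|\leq n^{o(1)}L\exp(-|Lr|^a-Lr^2).
\end{equation}
By \eqref{P}, the sum of $e^{-\ell\Re z}$ over the curves with at most $2K_1$ syllables is $e^{O(L\log n)}$. So, for any sum over such curves with weights in $[0,1]$, the range $z\notin\mathcal I$ contributes $o(1)$.

Now decompose each syllable according to $\cL=\cL_Y+\cT_Y$. Up to $o(1)$, the hyperbolic term is the integral against $\Phi$, over $\mathcal I$, of
\[\sum_{1\leq k\leq K_1}\frac1k\Tr\cL_Y^k+\sum_{J\geq1}\frac1J\sum_{2^{e_1}+\dots+2^{e_J}\leq K_1}\Tr\prod_{i=1}^J\big(\cS_YG_{e_i}\big).\]
Here the omitted curves have more than $K_1$ syllables, and the retained ones have at most $2K_1$.

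Put $Y'=\lceil n^{1-\kappa/10}\rceil$. In the terms with $J=1$, write $\cS_Y=(\cS_Y-\cS_{Y'})+\cS_{Y'}$. Consider the first sum together with the terms containing $\cS_Y-\cS_{Y'}$. By Lemma~\ref{tail}, we may a.a.s.\ replace $\cL_Y^k$ by $(\cL_Y^k)^\flat$ in them. Their integral is then, up to $o(1)$, of the form \eqref{zeta} with $\zeta$ supported on $|\gamma|=O(Y')$. So it equals $Z_n(g)+o_P(1)$.

\emph{The remaining terms.} By Lemma~\ref{density}, a.a.s.\ the eigenangles $\vartheta_j$ of each $\chi(c)$ satisfy
\[|\vartheta_j|\geq n^{-2},\qquad\sum_j(1+Y'|\vartheta_j|)^{-2}\leq\frac{n\log n}{Y'}.\]
Then \eqref{factor} gives $\|\cS_Y\|\leq n^{o(1)}$ and $\|\cS_{Y'}\|_{\HS}\leq n^{0.06\kappa}$ on $\mathcal I$. We use
\[|\Tr\cS_{Y'}G_e|\leq\|\cS_{Y'}\|_{\HS}\|G_e\|_{\HS},\qquad\Big|\Tr\prod_{i=1}^J\cS_YG_{e_i}\Big|\leq\prod_{i=1}^J\|\cS_Y\|\,\|G_{e_i}\|_{\HS}\quad(J\geq2).\]
Each $e_i$ takes $O(\log n)$ values, and $\sum2^{e_i}\leq K_1$. By Corollary~\ref{gaps}, the remaining terms add up to at most $n^{-0.2\kappa}\exp(C_0n^{-0.1\kappa}|Lr|)$.

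If $a$ is close enough to $1$, then $C_0n^{-0.1\kappa}|Lr|\leq\frac12|Lr|^a$ on $\mathcal I$. By \eqref{Phi}, the integral of these terms is at most $n^{-0.2\kappa+o(1)}$. This proves the proposition.\qed

\section{The bottom of the spectrum}\label{minimal}
\subsection{Proof of Theorem~\ref{ThmTW}}
Let $\mathcal F$ be the space of functions $f(a)=h(\sqrt a)$ on $\mathbb R$ with $g\in\mathcal G$. It is closed under multiplication by real polynomials and by $\cos(y\sqrt a)$, $y\in\mathbb R$. Choose $\theta>0$ such that $h_*(r)$ and $h_*(\theta r)$ have no common zero, and put
\[f_0(a)=h_*(\sqrt a)^2+h_*(\theta\sqrt a)^2.\]
Then $f_0\in\mathcal F$, $f_0>0$ on $\mathbb R$, and $f_0\geq1$ on $(-\infty,0]$.

Let $\Xi_n=\sum_je^{-a_j/L}\delta_{a_j}$. By Proposition~\ref{trunc}, $\Xi_n(f)=\frac1\pi\int r^2h+Z_n(g)+o_P(1)$. Moreover,
\begin{equation}\label{moments}
\E\,Z_n(g_1)\cdots Z_n(g_k)\to\cM(g_1\otimes\dots\otimes g_k).
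\end{equation}
This follows from Proposition~\ref{limit}. The cutoffs on word length differ only where $\wind\geq1$, and those terms tend to $0$ by Corollary~\ref{bounds}(a).

The GUE satisfies the same two statements. With $L=N^{1/3}$, put $Z_N'(g)=L^{-1}\sum_{l\geq1}g(l/L)X_l$. These variables satisfy \eqref{moments} by Proposition~\ref{gue}. Take $0\leq\Re\theta_j\leq\pi$. Poisson summation gives
\[Z_N'(g)=\sum_j\sum_{l\in\mathbb Z}h\big(L(\theta_j+2\pi l)\big)+L^2\big(g(2/L)-g(0)\big).\]
The last term tends to $2g''(0)=-\frac1\pi\int r^2h$. By the edge limit of the GUE~\cite{TW,So}, $L\max_j|\Im\theta_j|$ is tight. So the terms with $|\Re\theta_j+2\pi l|>\pi/2$ contribute $o_P(1)$. The others give $\Xi_N'(f)$, where $\Xi_N'=\sum_{\Re\theta_j\leq\pi/2}\delta_{L^2\theta_j^2}$. This process converges in distribution to the reflection $\Xi'$ of the Airy point process.

The variables $\Xi_n(f_0)$ are tight, so the measures $\Xi_n$ are tight in the vague topology. Let $\Xi$ be a limit along a subsequence. For $f_y=f_0\cos(y\sqrt a)$, we have
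\[(1+a^2)|f_y|\leq(1+a^2)\big(1+\cos^2(y\sqrt a)\big)f_0\in\mathcal F.\]
Hence large $|a|$ contribute uniformly little to $\Xi_n(f_y)$ in probability, and the variables $\Xi_n(f_y)$ converge jointly to the $\Xi(f_y)$. The same argument applies to $\Xi_N'$. All moments in \eqref{moments} are bounded, so they pass to the limit in distribution. Therefore
\begin{equation}\label{cos}
\E\prod_{i=1}^k\Xi(f_{y_i})=\E\prod_{i=1}^k\Xi'(f_{y_i})\qquad\text{for all }k\text{ and all }y_1,\dots,y_k\in\mathbb R.
\end{equation}

For $s>0$ we have $e^{-sa}=(4\pi s)^{-1/2}\int\cos(y\sqrt a)e^{-y^2/4s}\,\mathrm dy$. We integrate \eqref{cos} against these Gaussians. To justify Fubini's theorem, note that $|f_y|\leq\frac32f_0+\frac12f_{2y}$. By \eqref{cos}, these majorants have the same moments for $\Xi$ and for $\Xi'$. For $\Xi'$ the resulting integrals are finite, because the Airy correlation functions are bounded by products of a density which grows polynomially at one end and decays faster than exponentially at the other.

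It follows that the measures $\E(f_0\Xi)^{\otimes k}$ and $\E(f_0\Xi')^{\otimes k}$ have the same finite Laplace transform on $(0,\infty)^k$. So they are equal. Counts of a determinantal process in bounded sets have exponential moments, so its moment measures determine its law. Hence $\Xi$ has the law of $\Xi'$.

Since $e^{-a/L}\to1$ locally uniformly, $\sum_j\delta_{a_j}$ converges in distribution to $\Xi'$. No point escapes to $-\infty$, because $\sum_{a_j\leq0}(1+a_j^2)\leq\Xi_n((1+a^2)f_0)$ is tight. Thus the lowest $k$ points converge jointly, which is the theorem.\qed

\subsection{Proof of Theorem~\ref{ThmSig}}
Let $\pi_\infty$ be the regular representation of $\Gamma$, and put $c_0=1/100$. The first lemma is a quantitative strong convergence statement, proved by the method of \cite{CGTV,MS,CGV}.

\begin{lemma}\label{strong}
Let $0\neq|\blambda|\leq n^{c_0}$ and $d\leq n$. Let $P\in M_d(\mathbb C)\otimes\mathbb C[\Gamma]$ be supported on words with at most $n^{c_0}$ letters, and suppose that it has norm at most $1$ in every unitary representation. Then, for large $n$,
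\[\mathbb P\left[\|\pi_{\blambda}(\chi(P))\|\geq\|\pi_\infty(P)\|+n^{-c_0}\right]\leq\exp(-n^{2c_0}).\]
\end{lemma}
\begin{proof}
Doubling $d$, we may assume that $P$ is self-adjoint. Put $k=|\blambda|$. By inserting or deleting zeros, regard $\blambda$ as a signature of $U(N)$ for every $N\geq k$.

Let $x\in\mathbb C[\Gamma]$ have degree at most $q$, where $q\geq1$, and norm at most $1$ in every unitary representation. Then $\Psi_N(x):=N^{-k}\E_{U(N)}\Tr\pi_{\blambda}(\chi(x))$ has modulus at most $1$. Put $\mathsf d=10(kq)^2$. By \cite[Thm.~3.1(1)]{MS}, and by Weyl's dimension formula for the identity, there is a polynomial $p$ of degree at most $\mathsf d$ such that
\[\Psi_N(x)=p(1/N)\prod_{j=1}^{kq}(1-j^2/N^2)^{-\lfloor kq/j\rfloor}\qquad(N>kq).\]
As $|p(1/N)|\leq1$ for these $N$, the Markov brothers' inequality in the form \cite[Lemma~4.2]{MS} gives $|p^{(j)}(0)|\leq C^{j+1}\mathsf d^{4j}$. So the right-hand side, as a function of $t=1/N$, is holomorphic and bounded by an absolute constant on $|t|\leq\mathsf d^{-4}$. Its Taylor coefficients $\nu_j(x)$ are linear in $x$, and they satisfy
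\[|\nu_j(x)|\leq C\mathsf d^{4j},\qquad\Big|\Psi_N(x)-\sum_{j<m}\nu_j(x)N^{-j}\Big|\leq(C\mathsf d^4/N)^m\qquad(m\geq1,\ N\geq k).\]
For $N\leq2\mathsf d^4$, the second bound follows from the first.

Take $\phi:[-1,1]\to[0,1]$ equal to $0$ for $|t|\leq\|\pi_\infty(P)\|+\frac12n^{-c_0}$ and to $1$ for $|t|\geq\|\pi_\infty(P)\|+n^{-c_0}$. Using a rescaled cutoff of Gevrey class $2$, we may arrange that its $i$th Chebyshev coefficient is $O(\exp(-c\sqrt{in^{-c_0}}))$. Apply the preceding bounds to the normalized partial traces of the Chebyshev polynomials of $P$, and sum. This gives numbers $\nu_j$, independent of $N$ and $m$, with
\[\Big|\frac1{dN^k}\E_{U(N)}\Tr\phi\big(\pi_{\blambda}(\chi(P))\big)-\sum_{j<m}\nu_jN^{-j}\Big|\leq\big(Cm^{16}n^{25c_0}/N\big)^m.\]

Now let $N\to\infty$ with $n,P,\blambda$ fixed. By \cite{BC}, $\|\pi_{\blambda}(\chi(P))\|\leq\|\pi_\infty(P)\|+o_P(1)$. This norm is Lipschitz in the generators for the Hilbert--Schmidt metric, uniformly in $N$. By concentration of measure~\cite{MM}, the expectation above is then exponentially small in $N$. Hence every $\nu_j$ vanishes.

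Finally take $N=n$ and $m=\lceil n^{2c_0}\rceil$. The probability in question is at most $d\,n^k(Cn^{57c_0-1})^m\leq e^{-m}$.
\end{proof}

The second lemma adapts Haagerup's inequality~\cite{Haa} to the cusps.

\begin{lemma}\label{haagerup}
Let $R\geq1$, and let $b_V$ be operators indexed by the words with $\|V\|\leq e^R$. Then
\[\Big\|\sum_Vb_V\otimes\pi_\infty(V)\Big\|\lesssim R\Big(\sum_V(1+|V|)\|b_V\|^2\Big)^{1/2}.\]
\end{lemma}
\begin{proof}
It suffices to bound $\sum_{V,w}\|b_V\|\xi(w)\xi'(Vw)$ for non-negative unit vectors $\xi,\xi'\in\ell^2(\Gamma)$. Write $V=V_1V_2$, $w=V_2^{-1}v$ and $Vw=V_1v$, all reduced. Put $\mu_1=\mu(V_1|v)$ and $\mu_2=\mu(V_2^{-1}|v)$, with value $1$ if a factor is empty.

The last letters of $V_1$ and $V_2^{-1}$ differ, so at most one $\mu_i$ exceeds $1$. If $\mu_1>1$, the last run of $V_1$ continues into $v$, and hence not into $V_2$. It is therefore a run of $V$, of length at least $\mu_1$. The same applies to $\mu_2$. So for fixed $v$ and $V$, the sum of $\mu_1\mu_2$ over the cuts is $O(1+|V|)$.

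By Cauchy--Schwarz, the terms with a given $v$ are bounded by a constant times
\[\Big(\sum_V(1+|V|)\|b_V\|^2\Big)^{1/2}\Big(\sum_{V_1}\frac{\xi'(V_1v)^2}{\mu_1}\Big)^{1/2}\Big(\sum_{V_2}\frac{\xi(V_2^{-1}v)^2}{\mu_2}\Big)^{1/2},\]
where $\|V_i\|\lesssim e^R$. Apply Cauchy--Schwarz again in $v$. By Lemma~\ref{geom}(c), applied to the longest prefix that occurs, each value of $\xi^2$ or $\xi'^2$ receives total weight $O(R)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThmSig}]
We use Subsection~\ref{transfer} with the new parameters $\sigma=n^{-c_0/40}$ and $Y=\lceil\sigma^{-20}\rceil$, and with real $z\in[\frac12+\sigma,1]$.

In a finite-dimensional unitary representation, $\det(1-\cL)$ is the Selberg zeta function. This follows from \eqref{P} for large $\Re z$, and by analytic continuation for $\Re z>\frac12$. Since $\sigma^2=n^{-1/2000}$, it suffices to show that $1-\cL$ is invertible for all our $z$. By \eqref{factor}, $1-\cL=1-\cL_Y-\cD_1\cS_Y\cD_2$ with $\|\cS_Y\|\lesssim1/\sigma$. So it is enough to prove that
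\begin{equation}\label{goal}
1-\cL_Y\text{ is invertible}\qquad\text{and}\qquad\|\cD_2(1-\cL_Y)^{-1}\cD_1\|\leq\sigma^2.
\end{equation}

We first work in $\pi_\infty$. Group the paths $w$ into shells $e^{R-1}\leq\|w\|<e^R$, where $R=1,2,\dots$. A path in such a shell has $O(R)$ syllables, each with $O(Y)$ letters. Cutting out one cuspidal piece, as in Lemma~\ref{sums}, shows that $\sum(1+|w|)\|w\|^{-2}\lesssim R^2\log Y$ over the shell. Lemma~\ref{haagerup}, \eqref{P} and \eqref{gapwords} then give
\begin{align*}
\sum_{k\geq1}\|\cL_Y^k\|&\lesssim\sum_RR^3\sqrt{\log Y}\,e^{-2\sigma R},\\
\sum_{k\geq0}\|\cD_2\cL_Y^k\cD_1\|&\lesssim\sum_RR(R+\log Y)\,\frac{(YR+R^2\log Y)^{1/2}}{Y}\,e^{-2\sigma R}.
\end{align*}
Hence, in $\pi_\infty$,
\[\|(1-\cL_Y)^{-1}\|\leq\sigma^{-5},\qquad\|\cD_2(1-\cL_Y)^{-1}\cD_1\|\leq\sigma^{-5}Y^{-1/2}\leq\sigma^5.\]

To transfer these bounds, compress all coefficients to the first $\lceil(\log n)^2\rceil$ monomials of each Hardy space. By \eqref{P}, the errors are smaller than every power of $n$, in every unitary representation. The compressed operator $B=\sigma(1-\cL_Y)$ has norm $O(\sigma\log Y)\leq1$ in every unitary representation. In $\pi_\infty$ it satisfies $\|1-B^*B\|\leq1-\frac12\sigma^{12}$.

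By Lemma~\ref{strong}, $\|1-B^*B\|\leq1-\sigma^{13}$ in $\pi_{\blambda}\circ\chi$, outside an event of probability at most $\exp(-n^{2c_0})$. Then $B$ is invertible there, being an injective square matrix. In both representations, $B^{-1}$ equals
\[B':=\sum_{0\leq j<\sigma^{-14}}(1-B^*B)^jB^*\]
up to an error smaller than every power of $n$.

The polynomial $\cD_2B'\cD_1$ has degree $O(\sigma^{-34})\leq n^{c_0}$, and norm $O(\sigma^{-14})$ in every unitary representation. A second application of Lemma~\ref{strong} shows that its norm in $\pi_{\blambda}\circ\chi$ exceeds its norm in $\pi_\infty$ by at most $O(\sigma^{26})$. So, outside an event of probability $2\exp(-n^{2c_0})$,
\[\|(1-\cL_Y)^{-1}\|\leq\sigma^{-6},\qquad\|\cD_2(1-\cL_Y)^{-1}\cD_1\|\leq2\sigma^5\qquad\text{in }\pi_{\blambda}\circ\chi.\]

Take a union bound over the $\exp(O(n^{c_0}))$ signatures and over a net of values of $z$ with spacing $1/n$. Since $\|\partial_z\cL_Y\|\lessapprox1$, this gives \eqref{goal} for all $z\in[\frac12+\sigma,1]$ and all these signatures, with probability tending to $1$.
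\end{proof}

\section{Comments on higher signatures}\label{comments}
Theorem~\ref{ThmTW} settles the rate in \eqref{zargar} for the standard representation, and hence for its dual. For $|\blambda|\geq2$ we have only the non-optimal rate of Theorem~\ref{ThmSig}. The obstacle is that $\Tr\pi_{\blambda}(\chi(\gamma))$ involves several copies of the same curve, while the trace formula supplies the weight $e^{-\ell(\gamma)/2}$ only once. Proposition~\ref{apriori} does not control such sums. Since these bundles have rank at least of order $n^2$, one expects smaller fluctuations.

\begin{question}
For a fixed signature with $|\blambda|\geq2$, extended by zeros, is $\inf\Spec(\Delta_{\chi,\blambda})\geq\frac14-o(n^{-2/3})$ with probability tending to $1$?
\end{question}

\end{document}
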